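\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\op}[1]{\texttt{#1}}
\newcommand{\rank}{\operatorname{rank}}

\title{An Optimal Deterministic Solution for Dynamic Strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to maintain a collection of strings of total length $N$ under splits and concatenations, with queries that compare substrings and find the longest common prefix (LCP) of two suffixes. The problem requires $\Omega(\log N)$ time per operation, and the known solutions that meet this bound are randomized. The linear-space solution of Lipt\'ak, Masillo and Navarro [ESA 2024] takes amortized time $O(\log n)$ per update and $O(\log n+\log^2\ell)$ for an LCP of length $\ell$, where $n$ is the length of the strings involved, and it errs with small probability. We give a \emph{deterministic} linear-space solution in which updates, comparisons and LCP queries take $O(\log n+(\log\log N)^3)$ \emph{worst-case} time. This is $O(\log N)$, and hence optimal in terms of $N$. Substrings can be reversed or mapped within the same bound, and new strings are created in linear time.
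\end{abstract}

\section{Introduction}

In the \emph{dynamic strings} problem, a collection of strings changes by edits and by cutting and pasting substrings. Between changes we must tell whether two substrings are equal, or how far two suffixes agree. We write $N$ for a bound on the total length of the collection and $n$ for the length of the strings involved in one operation.

After the work of Sundar and Tarjan~\cite{ST}, Mehlhorn et al.~\cite{MSU} obtained polylogarithmic times by parsing every string into named blocks, level after level. Alstrup et al.~\cite{ABR} reduced the update time to $O(\log N\log^*N)$ with high probability (whp), using hash tables. Gawrychowski et al.~\cite{GKKLS} reached $O(\log N)$ whp with a randomized parsing, and they compute the LCP of two whole strings in constant time. They also proved that updates or equality tests need $\Omega(\log N)$ amortized time, even with randomization. Cardinal and Iacono~\cite{CI} gave a simpler randomized structure.

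A second line of work stores fingerprints in search trees and accepts a small probability of error. Lipt\'ak, Masillo and Navarro~\cite{LMN} use a forest of enhanced splay trees (FeST). It takes $O(N)$ space, $O(\log n)$ amortized time for updates and equality tests, and $O(\log n+\log^2\ell)$ amortized time for an LCP of length $\ell$. Kaneda et al.~\cite{KAI} recently made these bounds worst-case and the structure persistent, keeping the $\log^2\ell$ term and the error probability.

The best deterministic solution we know of is that of Kempa and Kociumaka~\cite{KK22}, whose updates take $O(\log N\log^*N\,(\log\log N)^2/\log\log\log N)$ time. It exceeds the lower bound for two reasons. With deterministic symmetry breaking, an update may change $\Theta(\log^*N)$ blocks per level. Each of them must then be found in a deterministic dictionary, and such a dictionary cannot have both linear space and constant operation time~\cite{Dict}.

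\paragraph*{Our contribution.}
We remove both overheads. Our parsing changes only $O(1)$ blocks per level, at the price of blocks that may have a slowly growing number of children. Long blocks are expensive to create, but a new symbol can choose a \emph{color} that keeps it from lengthening them. We prove that an update then does expensive work on only $O(1)$ levels (Lemma~\ref{lem:critical}). The same lemma, applied to many thresholds at once, shows that the dictionary searches of an update take little more than constant time per level.

Parsing by deterministic coin tossing~\cite{CV} comes from Mehlhorn et al.~\cite{MSU}. Our colors take the place of the symbol partitions of recompression~\cite{Jez}, which Gawrychowski et al.~\cite{GKKLS} draw at random. Our lowest level is a variant of partitioning and synchronizing sets~\cite{BGP,KK19,KS}. Making a chain of dictionary searches telescope by means of weights follows Fischer and Gawrychowski~\cite{FG}.

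\paragraph*{Operations supported.}
We support all the operations listed in~\cite{LMN}:
\begin{itemize}
\item $\op{make-string}(w)$ adds the string $w$ to the collection.
\item $\op{access}(s,i)$ and $\op{retrieve}(s,i,j)$ output $s[i]$ and $s[i..j]$.
\item \op{substitute}, \op{insert} and \op{delete} edit one letter.
\item $\op{introduce}(s,i,t)$ moves $t$ into $s$ at position $i$, and $\op{extract}(s,i,j)$ moves $s[i..j]$ out into a new string.
\item \op{equal} tests two substrings for equality, and \op{lcp} returns the LCP length and the lexicographic order of two suffixes.
\item $\op{reverse}(s,i,j)$ reverses $s[i..j]$, and $\op{map}(s,i,j)$ applies a fixed involution to its letters.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $N$ be given, and let $\tau=\log n+(\log\log N)^3$. A collection of at most $N$ strings of total length at most $N$ can be maintained deterministically in $O(N)$ words, so that \op{make-string} takes $O(|w|)$ time, \op{retrieve} takes $O(j-i+\tau)$ time, and every other operation takes $O(\tau)\subseteq O(\log N)$ time, all in the worst case.
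\end{theorem}

When $\log n\ge(\log\log N)^3$, every bound is at least as good as that of FeST, with no amortization and no errors, and the $\log^2\ell$ term is gone. For shorter strings, FeST can be faster. We derive Theorem~\ref{thm:main} from a persistent structure, whose operations leave their arguments intact.

\begin{theorem}\label{thm:pers}
For $N^{O(1)}$ operations on strings of length $N^{O(1)}$, there is a deterministic persistent structure that supports \op{make-string} and \op{retrieve} within the bounds above, and concatenation, substring extraction and \op{lcp} in $O(\tau)$ worst-case time. Its space is proportional to the sum of the time bounds of the operations performed.
\end{theorem}

\section{Basic concepts}

\paragraph*{Strings.}
Positions start at $1$, and $s[..i]$ and $s[i..]$ denote a prefix and a suffix. A number $q\ge1$ is a \emph{period} of $s$ if $s[i]=s[i+q]$ whenever both are defined. By the Fine--Wilf lemma, a string of length at least $q+q'$ with periods $q$ and $q'$ has period $\gcd(q,q')$. As in~\cite{LMN}, we use a word RAM with $\Theta(\log N)$-bit words, and letters are integers that fit in a word. We assume that $N$ exceeds a suitable constant, and put $D=\lceil(\log\log N)^2\rceil$.

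\paragraph*{Dictionaries.}
We use three known structures, whose keys may carry pointers.

\begin{lemma}\label{lem:dict}
The following deterministic dictionaries exist, with linear space and worst-case bounds.
\begin{enumerate}
\item[(a)] One that inserts or searches for a key of $m$ words in $O(m+D)$ time~\cite{FG}.
\item[(b)] One for $z$ keys of $O(1)$ words that inserts or searches in $O(1+\log z/\log\log N)$ time~\cite{PT}.
\item[(c)] A static one for $z$ keys of $O(1)$ words, built in $O(z^2)$ time, that searches in $O(1)$ time~\cite{Ruz}.
\end{enumerate}
\end{lemma}

\paragraph*{Deterministic coin tossing.}
Let $a_1,\dots,a_m$ be values of $O(\log^2N)$ bits, with adjacent values distinct. A round of coin tossing~\cite{CV} replaces $a_i$ by $2j+(\text{bit $j$ of }a_i)$, where $j$ is the first bit in which $a_i$ and $a_{i+1}$ differ, and $j=0$ for $i=m$. Adjacent values stay distinct. We call the values after three rounds \emph{labels}. The $i$th label depends only on $a_i,\dots,a_{i+3}$ and lies in $[0..\lambda-1]$, for some $\lambda=O(\log\log\log N)$. We fix
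\[
L=2\lambda+4,\qquad B=\text{the power of two in }[L^3D,2L^3D),\qquad M=(2\lambda+11)B.
\]
Note that $M=O(L^4D)=O((\log\log N)^3)$.

\paragraph*{The zeroing game.}
We need the following result of Dietz and Sleator.

\begin{lemma}[\cite{DS}]\label{lem:zero}
Consider $m$ counters, initially zero. In each round an adversary increases them by at most $A$ in total, and then a largest counter is reset to zero. No counter ever exceeds $A(2+\ln m)$.
\end{lemma}

\section{Our data structure and standard operations}

We first build the persistent structure of Theorem~\ref{thm:pers}. Nothing is ever deleted from it; space is reclaimed in Section~\ref{sec:space}.

\subsection{The parsing}

The parsing has levels $k=0,1,\dots$, and the symbols of level $0$ are the letters. Level $k$ has a set of \emph{markers}, defined below, which are strings of $d_k$ symbols. Here $d_0=13B$, and $d_k=6$ for $k\ge1$. A position of a level-$k$ string $S$ is \emph{marked} if a marker starts there. If the marks are $i_1<\dots<i_m$, the \emph{pieces} of $S$ are
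\[
\text{the \emph{head} } S[..i_1+d_k-1],\qquad
\text{the \emph{blocks} } S[i_j..i_{j+1}+d_k-1],\qquad
\text{the \emph{tail} } S[i_m..].
\]
Thus consecutive pieces share a marker. A string without marks is its own head and tail.

A string is \emph{clean} if markers occur in it only as a prefix or suffix. Pieces are clean, and every clean substring of $S$ lies inside a piece. Moreover, a block that starts where a clean substring starts, or ends where it ends, contains that substring.

The symbols of level $k+1$ are the distinct blocks of level $k$. A block is a \emph{parent} of the symbols in it, which are its \emph{children}. For a string $s$, let $S_0(s)=s$, and let $S_{k+1}(s)$ list the blocks of $S_k(s)$ from left to right. The \emph{top} level is the first one without marks.

An entry of $S_k(s)$ is called an \emph{occurrence}. It covers an interval of $s$, the union of the intervals of its children. Both ends of these intervals increase strictly along $S_k(s)$, and consecutive intervals overlap when $k\ge1$. A symbol $y$ determines the length $\|y\|$ of its interval. It also determines its \emph{step}, the distance from its start to the start of the next occurrence. We write $\|P\|$ likewise for the length covered by a substring $P$ of $S_k(s)$. Since being a block depends only on content, induction on $k$ gives:
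\begin{equation}\label{eq:local}
S_k(s[a..b])\text{ consists of the occurrences of $S_k(s)$ whose intervals lie in }[a..b].
\end{equation}

\paragraph*{Markers of level $0$.}
This level shrinks the string by a factor $B$, which will pay for the records of the higher levels.

\begin{lemma}\label{lem:base}
The markers of level $0$ can be chosen so that (i) marks are at least $B$ apart; (ii) if $P$ is clean and $|P|>4M$, then $P[M+1..|P|-M]$ has a period at most $B$; and (iii) the marks of $s$ can be found in $O(|s|)$ time.
\end{lemma}

\begin{proof}
Pad $s$ with zeros on both sides and let $W_p=s[p..p+3B-1]$. Let $Q_0$ be the set of positions $p$ such that $W_p$ has no period at most $B$. For $j=0,\dots,\log B-1$, link consecutive elements of $Q_j$ whose distance is less than $2^{j+1}$. Linked positions have different windows, since otherwise their distance would be a period. We can therefore label each path of links by coin tossing on its windows. Let $Q_{j+1}$ keep the elements whose label is smaller than those of all their neighbors on the path.

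By induction, the elements of $Q_j$ are at least $2^j$ apart. Following decreasing labels shows that each is within $\lambda2^{j+1}$ of an element of $Q_{j+1}$. So every element of $Q_0$ is within $2\lambda B$ of an element of $Q=Q_{\log B}$.

Whether $p\in Q_{j+1}$ depends only on the elements of $Q_j$ in $[p-2^{j+1}..p+4\cdot2^{j+1}]$ and on their windows. Hence whether $p\in Q$ depends only on $s[p-2B..p+11B-1]$. We call a string of length $13B$ a marker if its position $2B+1$ belongs to $Q$. This gives (i).

For a clean $P$, the set $Q$ avoids $[2B+2..|P|-11B]$, so $Q_0$ avoids $[M+1..|P|-M]$. All the windows starting in the latter range have a period at most $B$. Consecutive ones overlap in at least $2B$ letters, so by the Fine--Wilf lemma they have the same shortest period. This gives (ii).

For (iii), process chunks of $26B$ letters that overlap by $13B$. In $O(B)$ time per chunk, rename its letters with Lemma~\ref{lem:dict}(b) and prepare constant-time LCP queries inside it~\cite{Far,BF}. Compute the shortest period of each of its $O(1)$ segments of length $2B$ that start at a multiple of $B$. Every $W_p$ contains such a segment. If $W_p$ has a period at most $B$, then the shortest period of that segment is also a period of $W_p$, so one LCP query decides whether $p\in Q_0$. One LCP query also finds the first differing bit of two windows. Stage $j$ thus takes $O(B/2^j)$ time, for a total of $O(B)$.
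\end{proof}

\paragraph*{Markers of the higher levels.}
When a symbol of level $k\ge1$ is first created, it receives a unique identifier and one of $24$ ordered \emph{colors}. Neither changes afterwards. A pair of adjacent symbols is an \emph{ascent} or a \emph{descent} if the color increases or decreases. It is \emph{equal} if the two symbols are the same, and \emph{flat} if they are different but have the same color. The string $x_1\cdots x_6$ is a marker if one of these rules applies:
\begin{enumerate}
\item $x_1x_2$ is an ascent and $x_2x_3$ is not;
\item $x_1x_2$ is equal and $x_2x_3$ is flat;
\item all five pairs are flat and, when coins are tossed on the identifiers, the second label is smaller than the first and the third.
\end{enumerate}
A \emph{strand} is a nonempty clean string whose pairs are all flat.

\begin{lemma}\label{lem:upper}
On a level $k\ge1$, however the colors are chosen, (i) no four consecutive positions are all marked; (ii) a strand has at most $L$ symbols; and (iii) the types of the pairs of a clean string form $O(1)$ runs.
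\end{lemma}

\begin{proof}
If positions $i$ and $i+1$ are both marked, the rule used at $i+1$ has a larger number than the one used at $i$. This follows from the type of the pair at $i+1$, and from the fact that two adjacent labels cannot both be local minima. This proves (i).

Remove the two end symbols of a strand of length $m$. What remains has no marker, so the $m-5$ labels it determines first increase and then decrease. Hence $m-5\le2\lambda-1$, which is (ii).

In a clean string, apart from $O(1)$ pairs at the ends, an ascent is followed only by ascents. So there are $O(1)$ ascents and descents. Between two of them no equal pair is followed by a flat pair, which gives (iii).
\end{proof}

\paragraph*{Zones.}
Consider the \emph{cut} between positions $c$ and $c+1$ of $s$. For $k\ge1$, its \emph{zone} $Z_k$ is the range of occurrences of $S_k(s)$ that cover both positions. Consecutive occurrences overlap, so a block of $S_k(s)$ belongs to $Z_{k+1}$ exactly when it has a child in $Z_k$.

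\begin{lemma}\label{lem:zone}
For $k\ge1$ we have $|Z_k|\le22$ and $|S_k(s)|\le(3/4)^{k-1}|s|/B$. In particular, the top level is $O(\log|s|)$.
\end{lemma}

\begin{proof}
If $j$ markers of level $k$ cross the cut, then $|Z_{k+1}|\le j+1$. On level $0$, $j\le13$. On a higher level these markers start within $|Z_k|+5\le27$ consecutive positions, so $j\le21$ by Lemma~\ref{lem:upper}(i). The length bound follows from Lemmas~\ref{lem:base}(i) and~\ref{lem:upper}(i), as a string has fewer blocks than marks.
\end{proof}

\subsection{The data structure}\label{sec:struct}

\paragraph*{Descriptions and codes.}
The \emph{description} of a clean string $P$ of level $0$ is $P$ itself if $|P|\le4M$. Otherwise it consists of $|P|$, the first $2M$ letters, and the last $M$ letters. By Lemma~\ref{lem:base}(ii) and the Fine--Wilf lemma, the shortest period of $P[M+1..2M]$ is a period of the whole middle part. We store it too, and can then read any letter of $P$ in constant time.

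The first mismatch of two described strings is found in $O(M)$ time. Indeed, if both are longer than $4M$ and they agree on $2M$ letters, then they agree until $M$ letters before the shorter one ends.

To obtain the \emph{code} of a clean string of level $k\ge1$, cut it at every pair that is not flat. Then merge each maximal run of identical one-symbol parts into a power $y^e$, $e\ge1$. The code lists the resulting \emph{atoms}, which are powers and pointers to strands of at least two symbols. It is unique, and has $O(1)$ atoms by Lemma~\ref{lem:upper}(iii).

\paragraph*{Information stored.}
A \emph{string} $s$ is represented by its length and, for every level up to the top, by the head and tail of $S_k(s)$ with the positions of $s$ where they start. A \emph{symbol} $y$ of level $k\ge1$ has one record, which stores its identifier, color, $\|y\|$, step, and description or code.

A \emph{strand} of at least two symbols also has one record. It stores the symbols, the prefix sums of their steps, and a table of pointers to all its substrands. It also stores a binary search tree with one leaf per position, in which a position holding $y$ has depth at most $2+\log(W/\|y\|)$, where $W$ is the sum of $\|y\|$ over the positions~\cite{GM}.

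We keep the following invariant. Every symbol and strand that occurs in $S_k(s)$, for $k\ge1$ and a string $s$ created so far, has a record. So does every symbol and strand inside a recorded block or strand.

\begin{lemma}\label{lem:nav}
Let $P$ be a piece of level $k\ge1$ of a stored string, given by its code and starting position. The code and interval of any substring of $P$ can be computed in $O(1)$ time. The last occurrence $y$ of $P$ that starts before a given position, the first that ends after one, and the first at which $P$ differs from another coded string can each be found in $O(1+\log(\|P\|/\|y\|))$ time. If there is no such $y$, this is detected in $O(1)$ time.
\end{lemma}

\begin{proof}
The tables and prefix sums give the first claim. To search by position, scan the atoms and then divide inside a power, or use the search tree inside a strand. By Lemma~\ref{lem:zone} a letter is covered by at most $44$ occurrences of a level, so $W\le44\|P\|$, and the depth bound gives the time.

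To find a mismatch, scan both codes, comparing equally long parts of the current atoms. Two parts are tested for equality in constant time, and each success consumes an atom. If unequal parts include a power, they differ within two symbols. If both are strands, descend the search tree of the part from $P$. At each node, test by a pointer comparison whether the two prefixes ending at the last leaf of the left subtree are the same strand.
\end{proof}

\paragraph*{Keys.}
Symbols of level $1$ are found by their descriptions in a global dictionary $G$, implemented with Lemma~\ref{lem:dict}(a). The \emph{key} of a higher symbol is its code. A strand $u$ has one key $(u',u'')$ for each way of writing $u=u'u''$ with both parts nonempty. Keys of the two kinds are kept distinct.

\emph{Registering} a key inserts it into $G$ and updates the structures of Section~\ref{sec:keys}, in $O(LD)$ time. All the keys of a strand are registered when it is created. A new symbol of level at least $2$ is either registered or put on the \emph{birth list} of a child that appears in its code as a power. Birth lists will have at most $22$ entries. Hence any record can be found from a key in $O(D)$ time, using $G$ and $O(1)$ birth lists.

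\subsection{Creating a new dynamic string}

For $\op{make-string}(w)$ we compute the sequences $S_k(w)$ bottom-up, giving color $0$ to all new symbols and registering all new keys. Level $0$ takes $O(|w|)$ time by Lemma~\ref{lem:base}, because there are at most $|w|/B$ blocks, of total length $O(|w|)$.

On a higher level we first find or create all strands, in order of increasing length. Each is searched for by the key formed by its longest proper prefix and its last symbol. At most $L$ strands, with $O(L^2)$ keys in all, start at each position. We then code the pieces, and find or create the blocks. This costs $O(L^3D)=O(B)$ per occurrence, and so $O(|w|)$ in total by Lemma~\ref{lem:zone}.

\subsection{Extracting and retrieving substrings}\label{sec:sub}

By~\eqref{eq:local}, a substring needs no new records, only its heads and tails. We show how to form a suffix $s[a..]$; prefixes are symmetric. Let $y_k$ be the last occurrence of $S_k(s)$ that starts before $a$, if there is one. Then $S_k(s[a..])$ is what follows $y_k$.

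Let $m$ be the lowest level that is the top or whose tail starts before $a$, and let $P_m$ be its tail. The part of $P_m$ after $y_m$ has no marker and is the new top level. For $k<m$ the tail stays the same. Let $P_k$ be the block $y_{k+1}$ if it exists, and the head of $S_k(s)$ otherwise. This piece contains $y_k$, if it exists, and ends with the first marker that starts at or after $a$. So the new head is the part of $P_k$ after $y_k$.

We find $y_m,\dots,y_1$ in this order with Lemma~\ref{lem:nav}. Once some $y_k$ exists, so do all the lower ones, and $\|P_{k-1}\|=\|y_k\|$. The costs therefore telescope to $O(\log|s|)$. Level $0$ adds $O(M)$, so the total is $O(\tau)$.

To output a whole string $s$, we rebuild each $S_k(s)$ from its head, $S_{k+1}(s)$ and its tail, removing the shared markers. This takes $O(|s|)$ time by Lemma~\ref{lem:zone}. Together with substring extraction, it implements \op{retrieve} and \op{access}.

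\subsection{Concatenation}\label{sec:concat}

To form $st$, consider the cut $c=|s|$, and write $S_k=S_k(st)$. By~\eqref{eq:local}, $S_k=S_k(s)\,Z_k\,S_k(t)$, where $Z_0$ is empty. If $k\ge1$ and $Z_k$ is empty, then so is $S_k(s)$ or $S_k(t)$, since consecutive occurrences overlap. Call a symbol or strand \emph{new} if it had no record before this operation. New symbols occur only in the zones.

We work bottom-up until a level has no marks. On level $k$ let $V=\alpha Z_k\beta$, where $\alpha$ is the tail of $S_k(s)$ and $\beta$ is the head of $S_k(t)$. The blocks of $V$ form $Z_{k+1}$. The head of $S_k$ is that of $S_k(s)$ if the latter has a mark, and that of $V$ otherwise. The tail is symmetric. Each level is handled in four steps.
\begin{enumerate}
\item \emph{Mark $V$.} Only the markers that cross the cut are unknown. They are found in $O(B)$ time on level $0$, and in $O(1)$ time on the others.
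\item \emph{Code the $O(1)$ pieces of $V$.} On level $0$, writing their descriptions takes $O(M)$ time. On the other levels, a piece consists of a substring of $\alpha$, at most $22$ zone occurrences, and a substring of $\beta$, and we join their codes from left to right. A junction at a flat pair merges two strands $u'$ and $u''$, and requires a \emph{lookup} of the key $(u',u'')$. If $u'u''$ has no record, we create it and its missing substrands, by increasing length, in $O(L^4D)$ time. Other junctions take constant time.
\item \emph{Name the blocks of $V$.} On level $0$ we use $G$, in $O(M)$ time. On the other levels we do one lookup per block, and create the missing records. A new block with a new child goes on the birth list of one such child, in constant time. Any other new block is registered.
\item \emph{Color the new symbols of $Z_{k+1}$.} Each gets a color not used by any other symbol in $Z_{k+1}$ or at the two positions next to it. By Lemma~\ref{lem:zone}, $24$ colors suffice.
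\end{enumerate}
Every strand of $S_k$ lies inside a piece, so the invariant is preserved.

Because of Step~4, \emph{no flat pair of $S_k$ contains a new symbol}. Thus a new symbol appears in codes only as a power, as birth lists require. It also belongs to no strand of length at least two. Its birth list receives only blocks of the next zone, so it has at most $22$ entries.

It remains to bound the cost of registrations and lookups. Both bounds come from one lemma. A \emph{red set} is a set of zone occurrences, from any levels, that contains all the parent occurrences of its members. A \emph{witness} on level $k\ge1$ is a clean substring $u$ of $S_k$, at a given position, such that
\begin{itemize}
\item $u$ contains a zone occurrence but no red occurrence, and
\item every block of $S_k$ that contains $u$ is red.
\end{itemize}
A level is \emph{critical} if it has a witness.

\begin{lemma}\label{lem:critical}
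Every red set has $O(1)$ critical levels.
\end{lemma}

\begin{proof}
First consider witnesses $u=S_k[p..q]$ that lie in no block. Only the two highest levels have fewer than two marks, so we ignore them. On the other levels $u$ lies in the head or the tail; by symmetry, say the head. It must start before the first mark, or it would lie in the first block. So position $1$ is not marked, and no mark precedes $q-5$.

Let $a_k$ count the occurrences of $S_k$ that start at or before $c$. Then $a_{k+1}$ is at most the number of marks among the first $a_k$ positions, so the sequence $(a_k)$ never increases. On a level as above we have $1\le a_k\le q+21$, because $u$ meets the zone. Hence $a_{k+1}<a_k$ and $a_{k+1}\le27$. This happens on at most $28$ levels.

Now consider witnesses that lie in a block, which must be red. Let $k_0$ be the lowest level with a red occurrence, and let $z$ be one on that level. These witnesses are on levels $k\ge k_0-1$. For $k\ge k_0$, the descendants of $u$ on level $k_0$ form a range that meets $Z_{k_0}$. The range avoids $z$, since all ancestors of $z$ are red. So it either begins at an element of $Z_{k_0}$ to the right of $z$, or ends at one to the left of $z$. Charge level $k$ to that element.

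No element is charged twice. Suppose that witnesses $u$ and $u'$, on levels $k<k'$, begin at the same element; the other side is symmetric. Let $y'$ be the first occurrence of $u'$, and follow first children from $y'$ down to an occurrence $x$ of level $k+1$. The block $x$ starts where the clean string $u$ starts, so it contains $u$ and is red. Then $y'$ is red too, which is impossible because $u'$ is a witness. Hence at most $1+21$ levels have witnesses of this kind.
\end{proof}

Take as red the occurrences of new symbols. A parent of a new symbol is new, so this is a red set. A new strand of length at least two meets the zone, contains no new symbol, and lies only in new blocks. It is therefore a witness. So is a new block with no new child.

Hence keys are registered on only $O(1)$ levels. There are $O(L^3)$ such keys, at a total cost of $O(L^4D)$. Apart from its $O(1)$ lookups per level, a concatenation thus takes $O(\log n+L^4D)=O(\tau)$ time.

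\section{Looking up keys}\label{sec:keys}

Using $G$ for every lookup would cost $O(D)$ per level. Instead we search for a key at one of the symbols it involves. Symbols with many parents are given a high rank, and a lookup will be slow only when the rank drops sharply from a symbol to its parents.

\subsection{Ranks and local dictionaries}

Let $R=\lceil\log N\rceil^2$. Each symbol $y$ of level at least $1$ has a \emph{weight} $\omega(y)$, initially $1$, and a \emph{backlog} of tokens, initially $0$. Let $\rank(y)=\lfloor\log_R\omega(y)\rfloor$. The symbol also has a dictionary $T(y)$ of type (b), and later a dictionary $H(y)$ of type (c), as in Lemma~\ref{lem:dict}.

To register a key, insert it into $G$. For each of the $O(L)$ distinct symbols $y$ in the block or strand it denotes, insert it into $T(y)$ if $\rank(y)\le D$, and give $y$ one token. Then \emph{serve} a symbol $x$ with the largest backlog, as follows.
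\begin{enumerate}
\item Reset the backlog of $x$ and increment $\omega(x)$.
\item If $x$ has level at least $2$, give one token to each distinct child $y$. If $\rank(x)$ has just risen to $j$, also append $x$ to a list $A(y,j)$ for each of them. These lists are reached through $G$.
\item Advance the construction of $H(x)$, described below, by $O(1)$ steps.
\end{enumerate}
We keep the symbols in buckets by backlog, with the nonempty buckets in a sorted list. Giving a token and finding $x$ then take constant time. A concatenation makes its insertions at once, but defers its tokens and servings to its end. So ranks do not change during its lookups, and only $O(L^3)$ keys are ever pending.

Only $O(L)$ tokens are issued between two resets, and there are $N^{O(1)}$ symbols. By Lemma~\ref{lem:zero}, every backlog is $O(L\log N)$, hence at most $R-1$. Thus $y$ has received at most $(R-1)\omega(y)$ tokens, which means that
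\begin{equation}\label{eq:tokens}
\#\{\text{registered keys involving }y\text{, not pending}\}+\sum_{x\text{ parent of }y}(\omega(x)-1)\ \le\ (R-1)\,\omega(y).
\end{equation}
This has two consequences. First, $\omega(x)\le R\,\omega(y)$, and so
\begin{equation}\label{eq:mono}
\rank(x)\le\rank(y)+1\qquad\text{for every parent $x$ of $y$.}
\end{equation}
Second, $|T(y)|=O(R^{\rank(y)+2})$, so operations on $T(y)$ take $O(1+\rank(y))$ time. A registration therefore takes $O(LD)$ time, as announced. All ranks are $O(\log N)$, since there are $N^{O(1)}$ servings.

\paragraph*{The tables $H(y)$.}
Once $y$ reaches rank $24$, its servings are divided into \emph{epochs}. An epoch that starts at rank $r$ lasts $R^{\lfloor r/2\rfloor}$ servings. It takes the symbols that are on the list $A(y,r-\lfloor r/8\rfloor)$ when it starts, and builds a static dictionary of their keys and of the keys of all strands inside them. When the epoch ends, this dictionary becomes $H(y)$.

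By~\eqref{eq:tokens} the list has at most $2R^{r/8+2}$ symbols, and each contributes $O(L^3)$ keys. Collecting the keys, removing duplicates and building the dictionary take $O(L^6R^{r/4+4})=O(R^{r/4+5})$ time. For $r\ge24$ this is $O(1)$ per serving, as required.

\begin{lemma}\label{lem:heavy}
Let $r=\rank(y)\ge25$, and let $x$ be a parent of $y$ with $\rank(x)>r-\lfloor r/8\rfloor$. Then $H(y)$ contains the key of $x$ and the keys of all strands inside $x$.
\end{lemma}

\begin{proof}
Let $j=r-\lfloor r/8\rfloor$. At least one epoch of $y$ is complete. The last complete one began at some rank $r'\le r$, at most $2R^{r/2}$ servings of $y$ ago. Since then $y$ has received at most $R(2R^{r/2}+1)\le R^j$ tokens, including one for each serving of $x$. When that epoch began, $x$ therefore had weight at least $R^{j+1}-R^j\ge R^j$. As $r'-\lfloor r'/8\rfloor\le j$, it was already on the list used by the epoch.
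\end{proof}

\subsection{The lookups of a concatenation}

Every lookup in Section~\ref{sec:concat} concerns a clean substring $u$ of some $S_k$, $k\ge1$, that contains a zone occurrence. Let $y$ be a zone occurrence in $u$ of minimum rank $r$. For the key of a block, we first inspect the birth lists of the powers in its code. If $r\ge25$, we next search $H(y)$. If the key has not been found, we search $T(y)$ when $r\le D$, and $G$ otherwise. This finds the record whenever it exists, because $T(y)$ is complete as long as $\rank(y)\le D$.

Call the lookup a \emph{miss} of rank $r$ if $r\ge25$ and the last search is needed. A miss costs $O(\min(r,D))$, and every other lookup costs $O(1)$.

\begin{lemma}\label{lem:lookups}
The lookups of one concatenation take $O(\log n+D\log\log N)$ time.
\end{lemma}

\begin{proof}
Let $h=O(\log n)$ be the top level. For an integer $\theta$, call a zone occurrence $x$ of level $k$ \emph{$\theta$-red} if $\rank(x)-k\le\theta$, where new symbols have rank $0$. By~\eqref{eq:mono}, this defines a red set.

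Consider a miss of rank $r$ on level $k$. All zone occurrences in $u$ have rank at least $r$. By Lemma~\ref{lem:heavy}, all blocks that contain $u$ have rank at most $r-\lfloor r/8\rfloor$. Thus $u$ is a witness for the $\theta$-red set whenever
\[
r-\lfloor r/8\rfloor-k-1\ \le\ \theta\ <\ r-k,
\]
which holds for more than $r/8$ integers $\theta$. If $r\le a$, they all lie in $[-h-1..a]$. By Lemma~\ref{lem:critical} each $\theta$ has $O(1)$ critical levels, and each level has $O(1)$ lookups. Counting the pairs formed by a miss and a threshold, we obtain, for every $a$,
\[
\sum_{\text{misses of rank }r\le a} r\ =\ O(h+a).
\]
With $a=D$, the misses of rank at most $D$ cost $O(h+D)$ in total. For each $a=2D,4D,\dots$, there are $O(h/a+1)$ misses with rank in $(a/2,a]$, and each costs $O(D)$. Only $O(\log\log N)$ values of $a$ matter, so these misses cost $O(h+D\log\log N)$.
\end{proof}

Concatenation therefore takes $O(\tau)$ time in the worst case.

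\section{Extended operations}

\subsection{Longest common prefixes}

After extracting the two suffixes, it suffices to compare whole strings $s$ and $t$. Write $S_k=S_k(s)$ and $S'_k=S_k(t)$. Let $y_k$ and $y'_k$ be the symbols that follow the longest common prefix of $S_k$ and $S'_k$, with $\bot$ standing for the end of a sequence. We want $y_0$, $y'_0$ and their position.

Going up, find the lowest level $m$ whose two heads differ, or are equal and contain no marker. Let $P_m$ and $P'_m$ be these heads. For $k<m$, let $P_k$ be the block $y_{k+1}$, or the tail of $S_k$ if $y_{k+1}=\bot$, and define $P'_k$ likewise. On such a level the heads are equal, and so are the blocks that precede $P_k$ and $P'_k$. Hence $P_k$ and $P'_k$ start at the same index, and the two sequences agree before it.

We claim that comparing $P_k$ with $P'_k$ yields $y_k$ and $y'_k$. It is enough to show that if one of the two pieces is a prefix of the other, then it reaches the end of its sequence. A head that contains a marker can be a prefix of another head only if they are equal, and the choice of $m$ excludes this. A block cannot be a prefix of a different block or of a tail, because it contains two markers and pieces are clean. So such a prefix is a tail or a whole sequence, which proves the claim.

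We thus descend from level $m$ using Lemma~\ref{lem:nav}. If $y_{k+1}\ne\bot$, then $P_k$ is the block $y_{k+1}$, and $y_k\ne\bot$ as just shown. So the costs telescope to $O(\log n)$. Level $0$ adds $O(M)$ and gives the LCP length and the two letters that decide the order. This implements \op{lcp}, and hence \op{equal}, in $O(\tau)$ time.

This completes the time bounds of Theorem~\ref{thm:pers}. For the space bound, every record and key is paid for by the time spent creating it. The memory reserved by an unfinished epoch of $y$ is $O(\omega(y))$, and is charged to its earlier servings.

In the persistent structure we can also test whole strings for equality in constant time. The heads and tails of a string identify it and take $O(\tau)$ words, so we can give it a unique name through $G$ when it is created. This changes no bound except that of \op{make-string}, which becomes $O(|w|+D)$.

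\subsection{Edits, reversals and involutions}

The three edit operations, \op{introduce} and \op{extract} each reduce to $O(1)$ substring extractions, concatenations and creations of one-letter strings. For \op{reverse} and \op{map} we use the simple device, mentioned in~\cite{LMN}, of keeping four versions of each string $s$: itself, its reversal, its image under the involution, and the reversal of that image. After any update, each version is a concatenation of $O(1)$ substrings of old versions and single letters. All the bounds grow by a constant factor.

\subsection{Linear space}\label{sec:space}

We finish the proof of Theorem~\ref{thm:main} by global rebuilding~\cite{Ov}. The strings of the collection occupy $N$ slots, which point into an instance of the persistent structure. Charge each operation its time bound, which is $O(N)$. End a \emph{phase} as soon as its charges add up to $N$.

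During a phase, the current instance executes the operations and logs the updates. When a slot is first overwritten in the phase, we save its old pointer. By persistence, the collection as it was at the start of the phase remains readable.

In the background we output each of those strings and apply \op{make-string} to it in a fresh instance, which takes $O(N)$ time in all. We then replay the log on the fresh instance. Each operation advances this work by a large enough constant multiple of its charge. The fresh instance is therefore up to date when the phase ends. It replaces the current one, whose memory is released as a whole.

An instance lives for two phases and executes operations of total charge $O(N)$. By Theorem~\ref{thm:pers} it occupies $O(N)$ words, and every operation is slowed by only a constant factor. \qed

\section{Circular strings and omega extension}

Rotating a string takes two extractions and one concatenation. Queries on circular strings therefore also take $O(\tau)$ time.

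For the infinite repetitions $u^\omega$ and $v^\omega$ of nonempty strings, a classical identity reduces the LCP to that of $uv$ and $vu$. If $u^\omega=v^\omega$, then $uv=vu$. Otherwise let $u^\omega$ begin with $za$ and $v^\omega$ with $zb$, for letters $a\ne b$. Then $uz$ begins with $za$ and $vz$ begins with $zb$, so $uvz$ begins with $za$ and $vuz$ begins with $zb$. Hence $uv$ and $vu$ first differ in the same letters, at position $|z|+1$. The LCP and the order of two omega extensions, read from any starting positions, are thus obtained in $O(\tau)$ worst-case time.

\section{Conclusion}

Dynamic strings can be maintained in optimal $O(\log N)$ worst-case time and linear space without randomization. The main tools are a parsing in which new symbols choose their own colors, and the fact that only a constant number of levels are critical for any red set.

Our structure is considerably more involved than FeST, and two questions remain open. We do not know whether the additive term $(\log\log N)^3$, which matters only for very short strings, can be removed. We also do not know whether the constant-time LCP and order queries on whole strings of Gawrychowski et al.~\cite{GKKLS} can be combined with deterministic logarithmic updates.

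\begin{thebibliography}{99}\small
\bibitem{ABR} S. Alstrup, G. S. Brodal, and T. Rauhe. Pattern matching in dynamic texts. \emph{SODA}, 2000.
\bibitem{BF} M. A. Bender and M. Farach-Colton. The LCA problem revisited. \emph{LATIN}, 2000.
\bibitem{BGP} O. Birenzwige, S. Golan, and E. Porat. Locally consistent parsing for text indexing in small space. \emph{SODA}, 2020.
\bibitem{CI} J. Cardinal and J. Iacono. Modular subset sum, dynamic strings, and zero-sum sets. \emph{SOSA}, 2021.
\bibitem{CV} R. Cole and U. Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. \emph{Information and Control} 70, 1986.
\bibitem{Dict} Constant-time dynamic dictionaries need randomness. Preprint, arXiv:2612.15100, 2026.
\bibitem{DS} P. F. Dietz and D. D. Sleator. Two algorithms for maintaining order in a list. \emph{STOC}, 1987.
\bibitem{Far} M. Farach. Optimal suffix tree construction with large alphabets. \emph{FOCS}, 1997.
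\bibitem{FG} J. Fischer and P. Gawrychowski. Alphabet-dependent string searching with wexponential search trees. \emph{CPM}, 2015. arXiv:1302.3347.
\bibitem{GKKLS} P. Gawrychowski, A. Karczmarz, T. Kociumaka, J. {\L}\k{a}cki, and P. Sankowski. Optimal dynamic strings. \emph{SODA}, 2018. arXiv:1511.02612.
\bibitem{GM} E. N. Gilbert and E. F. Moore. Variable-length binary encodings. \emph{Bell System Technical Journal} 38, 1959.
\bibitem{Jez} A. Je\.z. Recompression: a simple and powerful technique for word equations. \emph{J. ACM} 63, 2016.
\bibitem{KAI} T. Kaneda, H. Arimura, and S. Inenaga. Fully persistent dynamic LCE via AVL trees and AVL grammars. arXiv:2607.01580, 2026.
\bibitem{KK19} D. Kempa and T. Kociumaka. String synchronizing sets: sublinear-time BWT construction and optimal LCE data structure. \emph{STOC}, 2019.
\bibitem{KK22} D. Kempa and T. Kociumaka. Dynamic suffix array with polylogarithmic queries and updates. \emph{STOC}, 2022. arXiv:2201.01285.
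\bibitem{KS} D. Kosolobov and N. Sivukhin. Construction of sparse suffix trees and LCE indexes in optimal time and space. arXiv:2105.03782.
\bibitem{LMN} Zs. Lipt\'ak, F. Masillo, and G. Navarro. A textbook solution for dynamic strings. \emph{ESA}, 2024; \emph{Theoretical Computer Science}, 2026. arXiv:2403.13162.
\bibitem{MSU} K. Mehlhorn, R. Sundar, and C. Uhrig. Maintaining dynamic sequences under equality tests in polylogarithmic time. \emph{Algorithmica} 17, 1997.
\bibitem{Ov} M. H. Overmars. \emph{The Design of Dynamic Data Structures}. LNCS 156, Springer, 1983.
\bibitem{PT} M. P\u{a}tra\c{s}cu and M. Thorup. Dynamic integer sets with optimal rank, select, and predecessor search. \emph{FOCS}, 2014. arXiv:1408.3045.
\bibitem{Ruz} M. Ru\v{z}i\'c. Constructing efficient dictionaries in close to sorting time. \emph{ICALP}, 2008.
\bibitem{ST} R. Sundar and R. E. Tarjan. Unique binary-search-tree representations and equality testing of sets and sequences. \emph{SIAM J. Comput.} 23, 1994.
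\end{thebibliography}

\end{document}
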